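\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\M}{\mathbb{M}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\QQ}{\mathcal{Q}}
\newcommand{\MM}{\mathcal{M}}
\newcommand{\ind}{\mathbf{1}}
\newcommand{\ran}{\operatorname{ran}}
\newcommand{\osc}{\operatorname{osc}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\spn}{\operatorname{span}}

\title{Kernel Approximation on Manifolds with Arbitrary Centers:\\ Removing the Mesh Ratio
\thanks{\emph{2020 Mathematics Subject Classification:} 41A05, 41A63, 46E35, 46B20}
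\thanks{\emph{Key words:} scattered data, bounded projectors, positive definite kernels, Sobolev spaces, Whitney extension problem}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
This paper shows that stable linear interpolation of scattered data needs no assumption on the geometry of the data sites. On a compact Riemannian manifold or on $\R^d$, for $1<p<\infty$ and any real $s>d/p$, every closed set admits a linear interpolation operator whose norm on the Sobolev space $H^s_p$ is bounded independently of the set. By duality, the space spanned by a Sobolev kernel with arbitrary centers is the range of a projector that is bounded on $L_q$, $1<q<\infty$, with no dependence on the \emph{mesh ratio}.

For integer $s$ and $p>d$, such operators were constructed by Fefferman, Israel and Luli. Our result gives linear extension operators in the whole range where Sobolev functions are continuous, including $L^{2,p}(\R^2)$ for $1<p<2$. The proof uses the refinement equation for B-splines to lift the problem to a weighted tree, where it is solved by induction on the dimension of a space of polynomials. An example with four centers shows that the projector has to depend on $q$.
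\end{abstract}

\section{Introduction}
Kernel methods are attractive for scattered data because they can be used wherever the data happen to lie. For a positive definite kernel $\kappa$ on a $d$-dimensional manifold $\M$ and any finite set $\Xi\subset\M$, the space
\[
S_\Xi=\spn\{\kappa(\cdot,\xi):\xi\in\Xi\}
\]
contains exactly one interpolant to given data on $\Xi$. The stability theory for these spaces is much more restrictive. Hangelbroek, Narcowich and Ward \cite{HNW}, building on work of Matveev \cite{Mat}, proved that interpolation with the reproducing kernel $\kappa_{m,\M}$ of $W_2^m(\M)$ has a Lebesgue constant controlled by the mesh ratio of $\Xi$, the quotient of its fill distance and its separation radius. With Sun \cite{HNSW}, they obtained a bound of the same kind for the least squares projector onto $S_\Xi$. Slowly varying densities are treated in \cite{Hang}. None of these results gives a uniform bound for sites that cluster freely, leave holes, or lie along curves.

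Univariate splines suffer from no such restriction. For arbitrary knots they are the range of projectors that are uniformly bounded on $L_q$ \cite{dB}, and by Shadrin's theorem \cite{Sha} the least squares projector is one of these. It is natural to ask whether, in several variables, the mesh ratio is a feature of particular schemes or an obstruction to all linear ones.

We show that it is not an obstruction. Let $\M$ be a compact Riemannian manifold or $\R^d$, let $1<p<\infty$ and let $s>d/p$. For \emph{every} finite set $\Xi\subset\M$ we construct Lagrange functions $\chi_\xi$, with $\chi_\xi(\zeta)=\delta_{\xi\zeta}$ on $\Xi$, such that
\begin{equation}\label{intro1}
\Bigl\|\sum_{\xi\in\Xi}f(\xi)\chi_\xi\Bigr\|_{H^s_p(\M)}\le C\|f\|_{H^s_p(\M)},\qquad C=C(\M,s,p).
\end{equation}
This is Theorem~\ref{main}, which also covers infinite closed sets. Thus a linear scheme produces, from any data, an interpolant whose Sobolev norm is within a fixed factor of the smallest possible. The dual statement is Theorem~\ref{kernel}. For $1<q<\infty$ and every $\Xi$, there is a linear projector $\PP_\Xi$ onto the space generated by $\kappa_{m,\M}$ for which
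\begin{equation}\label{intro2}
\|f-\PP_\Xi f\|_{L_q(\M)}\le C\,\dist_{L_q}(f,S_\Xi),\qquad C=C(\M,m,q).
\end{equation}
So near-best approximation from kernel spaces can always be achieved linearly.

Estimate (\ref{intro1}) also answers a question with a long history of its own, namely Whitney's problem of extending functions from an arbitrary set by a bounded linear operator. For $C^m(\R^d)$ this was solved by Fefferman \cite{Fef}. For Sobolev spaces of integer order $m$ and $p>d$, it was solved by Shvartsman \cite{Shv} when $m=1$, by Israel \cite{Isr} when $m=d=2$, and by Fefferman, Israel and Luli \cite{FIL} in general. The case $p=2$ is handled by orthogonal projection, that is, by kernel interpolation itself. In the remaining range $d/m<p\le d$, functions are continuous but their derivatives of order $m-1$ have no point values. There we know of results only for special sets, such as the Ahlfors regular sets of \cite{JW}. In the first case, $m=d=2$ and $1<p<2$, finite subsets of a line are treated in \cite{DFRS}. Carruth and Israel \cite{CI} showed that this case already contains an extension problem for weighted trees, which Fefferman and Klartag \cite{FK} solved for radially symmetric binary trees. Theorem~\ref{main} and its homogeneous version, Corollary~\ref{homog}, cover all sets and the whole range, and the theorem covers fractional orders as well. Their proofs do not use \cite{FIL}.

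Some limits of the result should be stated. Our operators depend on the exponent, and they are not the usual kernel interpolant or least squares projector. Section~\ref{example} shows that this dependence cannot be avoided. We do not treat $q=1$ or $q=\infty$ in (\ref{intro2}). We also make no claim about the cost of computing the operators, and we do not recover the sparse structure obtained in \cite{FIL} for $p>d$.

\subsection{Methodology}
A smooth function is described by one polynomial for each dyadic cube, and its norm is an $\ell_p$ sum of differences between the polynomials of neighboring cubes. This graph of cubes is far from being a tree. Our first step is to replace it by the tree of all \emph{chains} of nested B-spline supports. The refinement equation assigns a probability to each chain, and averaging over chains turns polynomials on the tree back into a smooth function while preserving interpolation conditions. Averaging over random decompositions is familiar from Lipschitz extension \cite{LN}. Here the B-splines supply smoothness of any order.

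The second step is a projection theorem for weighted trees whose nodes carry vectors in a fixed finite dimensional space $V$. It is proved by removing one vector $b$ from $V$ at a time. This is possible in two opposite situations. In the first, some function of small energy stays close to $b$. In the second, the $b$-component at every node can be read off from the data. A stopping time cuts an arbitrary tree into blocks of the first kind, and these blocks form a coarse tree of the second kind. The two levels are joined by a partition of unity, as in \cite{MB}. To show that the coarse tree is of the second kind, we turn a capacity condition into geometric decay. This is in the spirit of the decay argument for Lagrange functions in \cite{Mat,HNW}, and of Lewis's Hardy inequality for uniformly fat sets \cite{Lew}.

These steps prove (\ref{intro1}) for the Besov space $B^s_{p,p}$. To reach $H^s_p$ we note that, in any cube, the sites are either dense enough to determine polynomials or leave a hole. On cubes with holes the two norms are equivalent, by an observation of Frazier and Jawerth \cite{FJ}.

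\subsection{Outline}
Section~\ref{spaces} collects the facts about Sobolev spaces and kernels that we use. Section~\ref{trees}, which is the core of the paper, is purely finite dimensional and proves the projection theorem for trees. Section~\ref{interp} lifts the interpolation problem to a tree and proves the main theorems. Section~\ref{example} contains the example.

\subsection{Notation}
Throughout, $1<p<\infty$ and $q=p/(p-1)$. The manifold $\M$ is either $\R^d$ or a smooth, compact, $d$-dimensional Riemannian manifold without boundary. The space of polynomials of degree at most $n$ is $\Pi_n$. We write $A\lesssim B$ if $A\le CB$, and $A\approx B$ if also $B\lesssim A$. The parameters on which $C$ may depend are listed in each section, and they never include the data sites.

An \emph{interpolation operator} for a set $E$ is a linear map $\I$ of a space of continuous functions into itself such that $\I f=f$ on $E$, and $\I f$ depends only on $f|_E$.

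\section{Sobolev Spaces and Kernels}\label{spaces}
Fix $s>d/p$ and put $n=\lfloor s\rfloor$. Constants in this section depend on $d,s,p$ and on the index $a$ below.

\subsection{Background}\label{background}
\paragraph{Euclidean space}
For $1<a<\infty$ we write $F_a$ for the Triebel--Lizorkin space $F^s_{p,a}(\R^d)$. We need only $F_p=B^s_{p,p}(\R^d)$ and $F_2=H^s_p(\R^d)=(1-\Delta)^{-s/2}L_p$. The latter is $W^s_p$ when $s$ is an integer. The following three facts are standard \cite{FJ,Tri3}.

First, let $(\psi_I)$ be a basis of compactly supported Daubechies wavelets of class $C^{n+1}$, including the scaling functions at unit scale. Each $\psi_I$ is supported in a fixed dilate of a dyadic cube $Q_I$ of side $\ell_I\le1$. We normalize by $\|\psi_I\|_2^2=\ell_I^d$ and put $c_I(f)=\ell_I^{-d}\int f\psi_I$. Then $F_a$ consists of the series $f=\sum c_I\psi_I$ for which the right side of
\begin{equation}\label{wavelet}
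\|f\|_{F_a}\approx\Bigl\|\Bigl(\sum_I\bigl(\ell_I^{-s}|c_I|\ind_{Q_I}\bigr)^a\Bigr)^{1/a}\Bigr\|_p
\end{equation}
is finite. Since $s>d/p$, these series converge uniformly.

Second, suppose that $g_{j,k}$ ($j\ge0$, $k\in\mathbb Z^d$) is supported in a fixed dilate of $2^{-j}(k+[0,1]^d)$ and that $|D^\alpha g_{j,k}|\le 2^{j|\alpha|}t_{j,k}$ for $|\alpha|\le n+1$. Then
\begin{equation}\label{atoms}
\Bigl\|\sum_{j,k}g_{j,k}\Bigr\|_{F_p}^p\lesssim\sum_{j,k}2^{j(sp-d)}t_{j,k}^p .
\end{equation}

Third, the Hardy--Littlewood maximal operator $\MM$, applied termwise, is bounded on $L_p(\ell_a)$. This is the Fefferman--Stein inequality.

\paragraph{Manifolds and kernels}
On a compact manifold, $H^s_p(\M)=(1-\Delta)^{-s/2}L_p(\M)$ coincides with the space defined from $H^s_p(\R^d)$ by a finite atlas and a partition of unity \cite[Chapter 7]{Tri2}.

\begin{definition}\label{kerdef}
A continuous kernel $\kappa$ is a \emph{Sobolev kernel of order} $s>d$ if, for each $1<p<\infty$, there is an isomorphism $\LL:H^s_p(\M)\to L_p(\M)$ such that $f(\xi)=\int_\M\kappa(\cdot,\xi)\,\LL f$ for all $f\in H^s_p(\M)$ and $\xi\in\M$.
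\end{definition}

The kernel $\kappa_{m,\M}$ of \cite{HNW} has order $2m$, with the positive elliptic operator $\LL=\sum_{k\le m}(\nabla^k)^*\nabla^k$. The Mat\'ern kernel of any real order $s>d$ corresponds to $\LL=(1-\Delta)^{s/2}$.

\subsection{Oscillation bounds}
For a cube $Q$, let $\osc(f,Q)=\min_{P\in\Pi_n}\sup_Q|f-P|$. Let $\QQ_j$ be the family of overlapping cubes $2^{-j}(k+[0,n+3]^d)$, $k\in\mathbb Z^d$. Let $f^\sharp(x)$ be the supremum of $\ell^{-s}\osc(f,Q)$ over the dyadic cubes $Q\ni x$ of side $\ell\le1$.

\begin{lemma}\label{osclemma}
We have $\|f^\sharp\|_p\lesssim\|f\|_{F_a}$, and
\begin{equation}\label{oscsum}
\sum_{Q\in\QQ_0}\sup_Q|f|^p+\sum_{i\ge0}2^{i(sp-d)}\sum_{Q\in\QQ_i}\osc(f,Q)^p\lesssim\|f\|_{F_p}^p .
\end{equation}
\end{lemma}
\begin{proof}
Let $\gamma_j(Q)$ be the largest $|c_I(f)|$ with $\ell_I=2^{-j}$ and $\supp\psi_I\cap Q\ne\emptyset$. If $Q$ has side comparable to $2^{-i}$, Taylor's theorem gives
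\begin{equation}\label{oscwav}
\osc(f,Q)\lesssim\sum_{j\ge0}\min(1,2^{j-i})^{n+1}\gamma_j(Q).
\end{equation}
Choose $d/s<t<p$ and put $G=\sup_I\ell_I^{-s}|c_I(f)|\ind_{Q_I}$. For $x\in Q$ we have
\[
\gamma_j(Q)\lesssim2^{-js}\max(1,2^{j-i})^{d/t}\,\MM(G^t)(x)^{1/t}.
\]
As $d/t<s<n+1$, it follows that $f^\sharp\lesssim\MM(G^t)^{1/t}$. This gives the first claim.

Let $\alpha_j$ be $2^{j(s-d/p)}$ times the $\ell_p$ norm of the coefficients with $\ell_I=2^{-j}$, so that $\|\alpha\|_{\ell_p}\approx\|f\|_{F_p}$. The support of such a wavelet meets $\lesssim\max(1,2^{i-j})^d$ cubes of $\QQ_i$. By (\ref{oscwav}),
\[
2^{i(s-d/p)}\Bigl(\sum_{Q\in\QQ_i}\osc(f,Q)^p\Bigr)^{1/p}\lesssim\sum_{j<i}2^{-(i-j)(n+1-s)}\alpha_j+\sum_{j\ge i}2^{-(j-i)(s-d/p)}\alpha_j .
\]
Young's inequality bounds the second sum in (\ref{oscsum}). For the first, use $\sup_Q|f|\lesssim\sum_j\gamma_j(Q)$ in the same way.
\end{proof}

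\section{Projections on Trees}\label{trees}

\subsection{Systems}
Let $T$ be a finite tree with root $o$, drawn at the top. The parent of $u\ne o$ is $u'$, and we label the edge between them by $u$. The subtree $T_v$ consists of $v$ and its descendants. For $u\in T_v$, we denote by $(v,u]$ the path from $v$ to $u$ with $v$ omitted. An \emph{antichain} is a set of nodes none of which descends from another. For functions on $T$ we write
\[
\partial P_u=P_u-P_{u'},\qquad (H_vf)_u=\sum_{w\in(v,u]}f_w .
\]

Let $V$ be a real vector space of dimension $k$, with a Euclidean norm $|\cdot|_u$ for each node $u$. The induced norms on the exterior powers $\Lambda^rV$ are denoted in the same way.

\begin{definition}\label{domdef}
The norms are \emph{$K$-dominated} if $V$ has a basis $b_1,\dots,b_k$ such that, with $\beta_r=b_1\wedge\dots\wedge b_r$,
\[
\frac{|\eta|_u}{|\beta_r|_u}\le K\,\frac{|\eta|_v}{|\beta_r|_v}\qquad\text{for all } v\in T,\ u\in T_v,\ 1\le r\le k,\ \eta\in\Lambda^rV .
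\]
\end{definition}

Put $b=b_1$. The quotient norms on $V/\R b$ are again $K$-dominated, because the image of $\eta$ in $\Lambda^r(V/\R b)$ has norm $|b\wedge\eta|_u/|b|_u$.

\begin{definition}
A \emph{system} consists of $K$-dominated norms, weights $\sigma_u\ge0$ for $u\neq o$, and linear maps $A_u$ from $V$ into finite dimensional normed spaces $Z_u$, called \emph{anchors}. We identify it with the map $D:V^T\to Z$,
\[
DP=\bigl((\sigma_u^{1/p}\partial P_u)_{u\ne o},\ (A_uP_u)_{u\in T}\bigr),
\]
where $Z$ is the $\ell_p$ sum of the spaces $(V,|\cdot|_u)$, $u\ne o$, and $Z_u$, $u\in T$.
\end{definition}

We call $\|DP\|^p$ the energy of $P$. For a connected set $U\subset T$, the edges and anchors inside $U$ form a system $D_U$, and we abbreviate $D_{T_v}$ to $D_v$.

For any linear map $D$ into a finite dimensional normed space, let $\lambda(D)$ be the least number $\lambda\ge1$ such that some projection onto $\ran D$ has norm at most $\lambda$. Our goal is Theorem~\ref{treethm}: every system satisfies $\lambda(D)\le C(k,K,p)$. This is trivial for $k=0$. \emph{For the rest of this section we assume that it holds in dimension $k-1$ for every $K$.} All constants depend only on $k$, $K$ and $p$.

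Rescaling the norms and the weights, we may assume that $|b|_u=1$ for all $u$. Then
\begin{equation}\label{mono}
|x|_u\le K|x|_v\qquad(u\in T_v,\ x\in V).
\end{equation}

\subsection{Three elementary lemmas}
For linear maps $E$ and $D$ with the same domain, we write $E\prec D$ if $E=LD$ for a \emph{linear} map $L$, defined on the whole target space of $D$, with $\|L\|\lesssim1$.

\begin{lemma}[Comparison]\label{compare}
Let $D:X\to Z$ and $\widetilde D:\widetilde X\to\widetilde Z$ be linear. Then $\lambda(D)\lesssim\lambda(\widetilde D)$ in each of the following cases.
\begin{enumerate}
\item[(a)] There are linear maps $\iota:X\to\widetilde X$ and $\rho:\widetilde X\to X$ with $\rho\iota=1$, $\widetilde D\iota\prec D$ and $D\rho\prec\widetilde D$.
\item[(b)] $\ran D=\pi^{-1}(\ran\widetilde D)$, where $\pi:Z\to\widetilde Z$ is linear and has a linear right inverse $j$ with $\|\pi\|\|j\|\lesssim1$.
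\item[(c)] $Z=\widetilde Z$, and one of the ranges is a subspace of codimension at most $k$ in the other.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $\Pi$ be a projection onto $\ran\widetilde D$. In case (a), write $\widetilde D\iota=LD$ and $D\rho=L'\widetilde D$. Then $L'\Pi L$ projects onto $\ran D$. In case (b), use $1-j(1-\Pi)\pi$. For (c), recall that a subspace of dimension or codimension at most $k$ is the range of a projection of norm at most $k+1$. If $\ran D\subset\ran\widetilde D$, compose such a projection with $\Pi$. Otherwise use $\Pi+\Pi'(1-\Pi)$, where $\Pi'$ projects onto $(1-\Pi)\ran D$.
\end{proof}

By (c), imposing the condition $P_o=0$ changes $\lambda(D)$ by a bounded factor.

\begin{lemma}[Pruning]\label{prune}
Suppose that $D$ consists of a system on a core tree together with systems $D^w$ on disjoint trees, the root of $D^w$ being identified with a node $w$ of the core. If $\lambda(D^w)\lesssim1$ for all $w$, there are linear maps $A^\flat_w$ on $V$ such that
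\[
\|A^\flat_wP_w\|\lesssim\|D^wP\|\quad\text{for all }P,\qquad\text{and}\qquad\lambda(D)\lesssim\lambda(D^\flat),
\]
where $D^\flat$ is the core system with the $A_w^\flat$ adjoined to its anchors.
\end{lemma}
\begin{proof}
Let $\Pi_w$ be a projection of norm $\lesssim1$ onto $\{D^wP:P_w=0\}$. Then $(1-\Pi_w)D^wP$ depends only on $P_w$, and we call it $A^\flat_wP_w$. For fixed $P_w$, the vector $\Pi_wD^wP$ takes every value in $\ran\Pi_w$. Splitting the target of each $D^w$ as $\ker\Pi_w\oplus\ran\Pi_w$ therefore turns $\ran D$ into $\ran D^\flat\oplus\bigoplus_w\ran\Pi_w$.
\end{proof}

The next lemma is a simple form of the Hardy inequality on trees; cf.\ \cite{ARS}.

\begin{lemma}[Hardy inequality]\label{hardy}
Let $\nu,\delta\ge0$ satisfy $H_o\delta\lesssim1$ and $\sum_{w\in T_u}\nu_w\lesssim\sigma_u\delta_u^{p-1}$ for $u\ne o$. Then $\sum_u\nu_u(H_of)_u^p\lesssim\sum_{u\neq o}\sigma_uf_u^p$ for all $f\ge0$.
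\end{lemma}
\begin{proof}
If $\nu_u>0$, then $\delta>0$ on $(o,u]$, and H\"older's inequality gives $(H_of)_u^p\lesssim\sum_{w\in(o,u]}f_w^p\delta_w^{1-p}$. Multiply by $\nu_u$, sum, and exchange the order of summation.
\end{proof}

\subsection{Two ways of lowering the dimension}
We now treat the two situations in which $b$ can be factored out.

\begin{lemma}[Thin systems]\label{thin}
There is $\epsilon=\epsilon(k,K)\in(0,\frac1{4K})$ with the following property. Let the weights be positive and let $\Phi\in V^T$. Put $\delta_o=|\Phi_o-b|_o$ and $\delta_u=|\partial\Phi_u|_u$ for $u\ne o$. If
\[
\delta_o+H_o\delta\le\epsilon\qquad\text{and}\qquad\|D_u\Phi\|^p\lesssim\sigma_u\delta_u^{p-1}\quad(u\ne o),
\]
then $\lambda(D)\lesssim1$.
\end{lemma}
\begin{proof}
Give the root an artificial parent $o'$ with norm $|\cdot|_o$ and value $\Phi_{o'}=b$. By (\ref{mono}), both $\Phi_u$ and $\Phi_{u'}$ are within $1/2$ of $b$ in the norm $|\cdot|_u$. Choose functionals $\alpha_u,\mu_u$ of norm at most $2$ on $(V,|\cdot|_u)$ with $\alpha_u(\Phi_{u'})=\mu_u(\Phi_u)=1$. Define invertible maps of $V$ by
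\[
F_ux=x+\alpha_u(x)\,\partial\Phi_u,\qquad G_u=F_uG_{u'},\qquad G_{o'}=1 .
\]
Then $G_ub=\Phi_u$.

{\bf Step 1} We show that the norms $|x|'_u=|G_ux|_u$ are $6K$-dominated. Fix $r$ and write $N_u(\eta)=|\eta|_u/|\beta_r|_u$. The operator $\Lambda^rF_u-1$ has norm at most $C_k\delta_u$ with respect to $N_u$. Given $u\in T_v$ and $\eta\in\Lambda^rV$, put $\eta_w=\Lambda^r(G_wG_v^{-1})\eta$, and let $Y$ be the maximum of $N_w(\eta_w)$ on the path from $v$ to $u$. Since
\[
\eta_w-\eta=\sum_{x\in(v,w]}(\Lambda^rF_x-1)\eta_{x'},
\]
domination gives $N_w(\eta_w-\eta)\le C_kK^2\epsilon Y$. Choose $\epsilon$ so that $C_kK^2\epsilon\le1/(4K)$. Then $Y\le KN_v(\eta)+Y/2$, and so
\begin{equation}\label{gronwall}
N_u(\eta_u)\le2KN_v(\eta),\qquad N_u(\eta_u-\eta)\le\tfrac12N_v(\eta).
\end{equation}
The second inequality, with $v=o'$ and $\eta=\beta_r$, shows that $\frac12\le N_u(\Lambda^rG_u\beta_r)\le\frac32$ for all $u$. The first, applied to $\Lambda^rG_v\eta$, now gives the claim.

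{\bf Step 2} Substitute $P_u=G_uQ_u$, and let $D'$ be the system in the variable $Q$ with norms $|\cdot|'_u$, weights $\sigma_u$ and anchors
\[
A'_uQ_u=A_u\bigl(P_u-\mu_u(P_u)\Phi_u\bigr).
\]
These anchors annihilate $b$. Hence $\ran D'$ is the preimage of the range of a system on $V/\R b$ under the map that reduces each edge coordinate modulo $b$. Lemma~\ref{compare}(b) and the induction hypothesis give $\lambda(D')\lesssim1$.

{\bf Step 3} We compare $D$ and $D'$ on the functions with $P_o=0$. Identify $(V,|\cdot|'_u)$ with $(V,|\cdot|_u)$ by $G_u$. Since $G_u\partial Q_u=P_u-F_uP_{u'}$, we have $D'Q=DP-EP$, where
\[
EP=\bigl((\sigma_u^{1/p}\alpha_u(P_{u'})\,\partial\Phi_u)_{u\ne o},\ (\mu_u(P_u)A_u\Phi_u)_u\bigr).
\]
If $z_w$ are the edge coordinates of $DP$, then $P_u=\sum_{w\in(o,u]}\sigma_w^{-1/p}z_w$. If they are those of $D'Q$, then $P_u=\sum_{w\in(o,u]}\sigma_w^{-1/p}G_uG_w^{-1}z_w$. Each formula defines a linear map $z\mapsto P$ for arbitrary $z$. By (\ref{mono}) and (\ref{gronwall}), both maps satisfy $|P_u|_u+|P_{u'}|_u\lesssim(H_of)_u$ with $f_w=\sigma_w^{-1/p}|z_w|_w$. Consequently
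\[
\|EP\|^p\lesssim\sum_{u\ne o}\bigl(\sigma_u\delta_u^p+\|A_u\Phi_u\|^p\bigr)(H_of)_u^p\lesssim\|z\|^p,
\]
by Lemma~\ref{hardy} and the hypothesis on $\|D_u\Phi\|$. Thus $E\prec D$ and $E\prec D'$, whence $D\prec D'\prec D$. Parts (a) and (c) of Lemma~\ref{compare} finish the proof.
\end{proof}

\begin{lemma}[Thick systems]\label{thick}
Suppose that for each $u\ne o$ there is a functional $e_u$ of norm $\lesssim1$ on $(V,|\cdot|_u)$, with $e_u(b)=1$, such that $\sigma_u^{1/p}e_u$ is a component of the anchor $A_u$. Then $\lambda(D)\lesssim1$.
\end{lemma}
\begin{proof}
The map $x\mapsto(x\bmod b,\,e_u(x))$ and its inverse have norm $\lesssim1$, and $e_u(\partial P_u)=e_u(P_u)-e_u(P_{u'})$. Therefore $D\prec D'\prec D$, where
\[
D'P=\bigl((\sigma_u^{1/p}\partial P_u\bmod b)_{u\ne o},\ (A'_uP_u)_u\bigr),\qquad A'_ux=\bigl(A_ux,\ (\sigma_w^{1/p}e_w(x))_{w'=u}\bigr),
\]
with $\ell_p$ norms throughout. Reduce the target of each $A'_u$ modulo the vector $A'_ub$. This quotient map has a linear right inverse of norm at most $2$, and $\ran D'$ is the preimage of the range of a system on $V/\R b$. Apply Lemma~\ref{compare} and the induction hypothesis.
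\end{proof}

\subsection{Cutting the tree into blocks}\label{blocks}
Now let $D$ be an arbitrary system, and put $M=4/\epsilon$. Edges of weight zero split $D$ into an $\ell_p$ sum of independent systems, so we may assume that all weights are positive. We may also assume that
\begin{equation}\label{stiff}
\sigma_u\ge M^p\sum_{w\in T}\|A_wb\|^p\qquad(u\neq o).
\end{equation}
To arrange this, replace each edge $u$ by a path of $l$ edges of weight $l^{p-1}\sigma_u$, with $l$ large, giving the new nodes the norm $|\cdot|_u$ and no anchors. Lemma~\ref{compare}(a) applies with constant $1$, where $\iota$ is linear interpolation along the paths and $\rho$ is restriction.

\paragraph{Conductance}
The norms $[x]_u=\max_{w\in T_u}|x|_w$ decrease down the tree, and they satisfy $|x|_u\le[x]_u\le K|x|_u$ and $[b]_u=1$. Put
\[
\tau_u(x)=\max_{t\in\R}\bigl(t-M[x-tb]_u\bigr).
\]
This function is positively homogeneous and $M$-Lipschitz with respect to $[\cdot]_u$, and $\tau_u\ge\tau_{u'}$. Define
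\[
\Gamma_v=\inf\{\|D_vP\|^p:\tau_v(P_v)\ge1\},\qquad\omega_u=(\Gamma_u/\sigma_u)^{1/(p-1)} .
\]
Roughly, $\Gamma_v$ is the energy forced on $T_v$ by a value close to $b$ at $v$. By homogeneity,
\begin{equation}\label{lower}
\|D_vP\|^p\ge\Gamma_v\,\tau_v(P_v)_+^p\qquad\text{for all }P.
\end{equation}
Let $\Phi^v$ minimize $\|D_vP\|$ subject to $[P_v-b]_v\le1/M$.

\begin{lemma}\label{conduct}
For every node $v$ and every $u\in T_v\setminus\{v\}$,
\begin{align}
\|D_v\Phi^v\|^p&\le\Gamma_v,\qquad M|\partial\Phi^v_u|_u\le1,\qquad\omega_u\le1,\label{c1}\\
\|D_u\Phi^v\|^p&\le\sigma_u|\partial\Phi^v_u|_u^{p-1}\,|\Phi^v_u|_u,\label{c2}\\
\Gamma_v&\ge\sum_{w'=v}e^{-C\omega_w}\Gamma_w.\label{c3}
\end{align}
\end{lemma}
\begin{proof}
If $\tau_v(P_v)\ge1$, then $[P_v/t-b]_v\le1/M$ for some $t\ge1$. This gives the first inequality in (\ref{c1}). Testing with the constant function $b$ shows that $\Gamma_v\le\sum_w\|A_wb\|^p$ for all $v$, so the other two follow from (\ref{stiff}).

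For (\ref{c2}), multiply $\Phi^v$ by $t$ on $T_u$ and differentiate the energy at $t=1$.

For (\ref{c3}), let $\tau_v(P_v)\ge1$, let $w$ be a child of $v$, and put $x=MK|\partial P_w|_w$. Then $\tau_w(P_w)\ge1-x$. By (\ref{lower}) and H\"older's inequality,
\[
\sigma_w|\partial P_w|_w^p+\|D_wP\|^p\ge\sigma_w(MK)^{-p}x^p+\Gamma_w(1-x)_+^p\ge\Gamma_w\bigl(1+(MK)^q\omega_w\bigr)^{1-p}.
\]
Sum over $w$.
\end{proof}

\paragraph{The stopping time}
Given $v$, put $\delta^v_u=M|\partial\Phi^v_u|_u+\omega_u$ and $h^v=H_v\delta^v$ on $T_v$. Define the \emph{block} of $v$ and its \emph{successors} by
\[
B_v=\{u\in T_v\setminus\{v\}:h^v_{u'}<1\},\qquad S_1(v)=\{w\in B_v:h^v_w\ge1\}.
\]
Let $S_0(v)=\{v\}$, let $S_{j+1}(v)$ consist of the successors of the nodes of $S_j(v)$, and let $S=\bigcup_jS_j(o)$. The successor relation makes $S$ a tree, the \emph{coarse tree}. The blocks $B_v$, $v\in S$, partition $T\setminus\{o\}$. By (\ref{c1}), $h^v\le3$ on $B_v$. Hence, for $u\in B_v$,
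\begin{equation}\label{smallvar}
|\Phi^v_v-b|_v+\sum_{w\in(v,u]}|\partial\Phi^v_w|_w\le\epsilon,\qquad\|D_u\Phi^v\|^p\le2\sigma_u|\partial\Phi^v_u|_u^{p-1}.
\end{equation}
The second inequality follows from the first, (\ref{mono}) and (\ref{c2}). Finally, for $v\in S$ and $u\in B_v$, we put $m_u=\sigma_u(\delta^v_u)^p$.

\begin{lemma}\label{blocklemma}
For $v\in S$ and $f\ge0$,
\begin{align}
\sum_{u\in B_v}m_u&\lesssim\Gamma_v,\label{mass}\\
\sum_{u\in B_v}m_u(H_vf)_u^p+\sum_{w\in S_1(v)}\Gamma_w(H_vf)_w^p&\lesssim\sum_{u\in B_v}\sigma_uf_u^p.\label{poincare}
\end{align}
\end{lemma}
\begin{proof}
Let $u\in\{v\}\cup B_v$. Since $H_v\omega\le3$ on $B_v$, iterating (\ref{c3}) shows that the sum of $\Gamma_w$ over any antichain in $B_v\cap T_u$ is $\lesssim\Gamma_u$. This applies to $S_1(v)\cap T_u$. It also applies, for each $t\in(0,3]$, to the set of $w\in B_v\cap T_u$ with $(H_v\omega)_{w'}<t\le(H_v\omega)_w$. Integrating in $t$ gives
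\[
\sum_{w\in B_v\cap T_u}\sigma_w\omega_w^p=\sum_{w\in B_v\cap T_u}\Gamma_w\omega_w\lesssim\Gamma_u .
\]
For $u=v$, this and (\ref{c1}) give (\ref{mass}). For $u\in B_v$ we use (\ref{smallvar}) and $\Gamma_u=\sigma_u\omega_u^{p-1}$ to get
\[
\sum_{w\in B_v\cap T_u}m_w+\sum_{w\in S_1(v)\cap T_u}\Gamma_w\lesssim\sigma_u|\partial\Phi^v_u|_u^p+\|D_u\Phi^v\|^p+\Gamma_u\lesssim\sigma_u(\delta^v_u)^{p-1}.
\]
Now (\ref{poincare}) follows from Lemma~\ref{hardy} on the tree $\{v\}\cup B_v$.
\end{proof}

\subsection{The coarse tree is thick}
The next lemma shows that the $b$-components at all the nodes of $S$ can be recovered simultaneously from $DP$.

\begin{lemma}\label{bessel}
There are functionals $e_v$, $v\in S$, with $e_v(b)=1$ and $|e_v(x)|\le2M[x]_v$, such that the map $E:P\mapsto(\Gamma_v^{1/p}e_v(P_v))_{v\in S}\in\ell_p(S)$ satisfies $E\prec D$.
\end{lemma}
\begin{proof}
Let $N\ge2$ be an integer. The constants in Steps 1 and 2 do not depend on $N$. For $v\in S$, let $U_v$ consist of $v$ and the blocks $B_w$ with $w\in S_j(v)$, $0\le j<N$. Every node of $T_v\setminus U_v$ lies below $S_N(v)$. Define
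\begin{align*}
a_v&=\min\Bigl\{\|D_{U_v}P\|^p:\ [P_v-b]_v\le\tfrac1{2M}\Bigr\},\\
c_v&=\min\Bigl\{\sum_{u\in U_v\setminus\{v\}}\sigma_uf_u^p:\ f\ge0,\ H_vf\ge1\text{ on }S_N(v)\Bigr\}.
\end{align*}

{\bf Step 1} We claim that $\Gamma_v\le C_1(a_v+c_v)$. Let $P$ and $f$ be the two minimizers. Put $g_u=f_u+|\partial P_u|_u$ and $\chi=(1-H_vg)_+$. Since $\chi$ vanishes on $S_N(v)$, extending $\chi P$ by zero to $T_v$ adds no energy. We have
\[
\partial(\chi P)_u=\chi_u\,\partial P_u+(\partial\chi_u)P_{u'},\qquad|\partial\chi_u|\le g_u .
\]
If $\partial\chi_u\ne0$, then $(H_vg)_{u'}<1$, so $|P_{u'}|_u\lesssim1$. Thus $\|D_v(\chi P)\|^p\lesssim a_v+c_v$. Since $\chi_v=1$ and $\tau_v(P_v)\ge1/2$, the claim follows from (\ref{lower}).

{\bf Step 2} Call $v$ \emph{local} if $\Gamma_v\le2C_1a_v$. For such $v$ we find $e_v$ with
\begin{equation}\label{local}
\Gamma_v^{1/p}e_v(P_v)=L_v(DP),
\end{equation}
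where $L_v$ is a functional on $Z$ of norm $\lesssim1$ that involves only the coordinates of $D_{U_v}$. If $\Gamma_v=0$, any norming functional of $b$ will do. Otherwise $a_v>0$, and the open convex symmetric set $\{P_v:\|D_{U_v}P\|^p<a_v\}$ misses the ball $[x-b]_v\le1/(2M)$. Let $e_v\ne0$ separate them, so that its supremum over the first set is at most $e_v(b)-\|e_v\|/(2M)$. Here $\|e_v\|$ is the norm dual to $[\cdot]_v$. The supremum is nonnegative, so we can normalize to $e_v(b)=1$. Then $\|e_v\|\le2M$ and $|e_v(P_v)|\le a_v^{-1/p}\|D_{U_v}P\|$, and the Hahn--Banach theorem gives (\ref{local}).

If $v$ is not local, then $0<\Gamma_v\le2C_1c_v$. By the minimax theorem, there is a probability measure $\mu=\mu_v$ on $S_N(v)$ with $\int H_vf\,d\mu\le c_v^{-1/p}(\sum\sigma_uf_u^p)^{1/p}$ for all $f\ge0$. Equivalently,
\begin{equation}\label{flow}
\sum_{u\in U_v\setminus\{v\}}\sigma_u^{1-q}\mu(T_u)^q\le c_v^{1-q}\lesssim\Gamma_v^{1-q}.
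\end{equation}
Let $w\in S_j(v)$ with $1\le j<N$. Since $h^w\ge1$ on $S_1(w)$, H\"older's inequality and (\ref{mass}) give
\[
\mu(T_w)\le\sum_{u\in B_w}\delta^w_u\,\mu(T_u)\lesssim\Gamma_w^{1/p}\Bigl(\sum_{u\in B_w}\sigma_u^{1-q}\mu(T_u)^q\Bigr)^{1/q}.
\]
Put $t_{vw}=\mu(T_w)(\Gamma_v/\Gamma_w)^{1/p}$, or $t_{vw}=0$ if $\mu(T_w)=0$. As the blocks are disjoint, (\ref{flow}) implies
\begin{equation}\label{pigeon}
\sum_{j=1}^{N-1}\ \sum_{w\in S_j(v)}t_{vw}^q\le C_2 .
\end{equation}
We now fix $N$ so that $C_2/(N-1)\le2^{-q}$.

{\bf Step 3} We assign to each $v\in S$ an integer $1\le j(v)<N$, working down from the root. If the coarse parent of $v$ has been assigned $j\ge2$, put $j(v)=j-1$. Otherwise, or if $v=o$, call $v$ \emph{selected}. For a selected local node put $j(v)=1$. For a selected node that is not local, use (\ref{pigeon}) to choose $j(v)$ with
\begin{equation}\label{gain}
\sum_{w\in S_{j(v)}(v)}t_{vw}^q\le2^{-q}.
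\end{equation}
Write $W(v)=S_{j(v)}(v)$. Every $W(v)$ consists of selected nodes. The sets $W(v)$ with $v$ selected are disjoint, and each node lies in at most $N$ of the sets $W(v)$ altogether.

Working up from the leaves, we define for each $v$ that is not local
\[
e_v=\sum_{w\in W(v)}\mu_v(T_w)\,e_w .
\]
This is a convex combination, so $e_v(b)=1$ and $|e_v(x)|\le2M[x]_v$. Put $y=EP$. Since $P_v=P_w-\sum_{u\in(v,w]}\partial P_u$, we have
\begin{equation}\label{recursion}
y_v=\sum_{w\in W(v)}t_{vw}y_w+L_v(DP),\qquad L_v(z)=-\Gamma_v^{1/p}\sum_{w\in W(v)}\mu_v(T_w)\sum_{u\in(v,w]}\sigma_u^{-1/p}e_w(z_u).
\end{equation}
Here $|L_v(z)|\lesssim\Gamma_v^{1/p}\sum_{u\in U_v\setminus\{v\}}\sigma_u^{-1/p}\mu_v(T_u)|z_u|_u$, so $\|L_v\|\lesssim1$ by (\ref{flow}).

Together, (\ref{local}) and (\ref{recursion}) read $y=\mathbf ty+L(DP)$. The map $L=(L_v):Z\to\ell_p(S)$ has norm $\lesssim1$, because each node lies in at most $N+1$ of the sets $U_v$. The matrix $\mathbf t$ has nonzero columns only at selected nodes, and it has norm $\lesssim1$ on $\ell_p(S)$ by (\ref{pigeon}). Its restriction to the selected rows has norm at most $1/2$, by (\ref{gain}) and disjointness. A Neumann series on the selected nodes shows that $\|(1-\mathbf t)^{-1}\|\lesssim1$, and $E=(1-\mathbf t)^{-1}LD$.
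\end{proof}

\subsection{The projection constant is bounded}
We can now complete the induction.

\begin{theorem}[Trees]\label{treethm}
Every system with $K$-dominated norms on a space of dimension $k$ satisfies $\lambda(D)\le C(k,K,p)$.
\end{theorem}
\begin{proof}
We use the reductions and the notation of Section~\ref{blocks}. For $v\in S$ define the patch
\[
\Omega_v=\{v\}\cup B_v\cup\bigcup_{w\in S_1(v)}B_w .
\]

{\bf Step 1} Each patch satisfies $\lambda(D_{\Omega_v})\lesssim1$. Indeed, by (\ref{smallvar}), Lemma~\ref{thin} applies to the system on $\{w\}\cup B_w$ with $\Phi=\Phi^w$. So we may prune these systems, for $w\in S_1(v)$, from $\Omega_v$. The new anchors satisfy $\|A^\flat_w\Phi^v_w\|\lesssim\|D_w\Phi^v\|$. By (\ref{smallvar}) again, Lemma~\ref{thin} applies to the pruned system on $\{v\}\cup B_v$ with $\Phi=\Phi^v$.

{\bf Step 2} Consider families $\mathbf P=(P^v)_{v\in S}$ of independent functions $P^v\in V^{\Omega_v}$, and put
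\[
\widetilde D\mathbf P=\Bigl((D_{\Omega_v}P^v)_{v\in S},\ \bigl(\Gamma_w^{1/p}(P^w_w-P^v_v)\bigr)_{v\in S,\,w\in S_1(v)},\ \bigl(\Gamma_w^{1/p}e_w(P^w_w)\bigr)_{w\in S}\Bigr).
\]
The middle terms are measured in $|\cdot|_w$. This is a system on the coarse tree, with weights $\Gamma_w$ and with a copy of $\Omega_v$ attached at each $v$. By Step 1 the copies can be pruned, and what remains satisfies the hypothesis of Lemma~\ref{thick}. Hence $\lambda(\widetilde D)\lesssim1$.

{\bf Step 3} It remains to apply Lemma~\ref{compare}(a). Let $\iota P=(P|_{\Omega_v})_v$. Then $\widetilde D\iota\prec D$. For the first group of coordinates this holds because each node lies in at most three patches. For the second it follows from $P_w-P_v=\sum_{u\in(v,w]}\partial P_u$, (\ref{mono}) and (\ref{poincare}). For the third it is Lemma~\ref{bessel}.

Define $\rho\mathbf P=P^o$ on $\{o\}\cup B_o$. For $v\in S$, $w\in S_1(v)$ and $u\in\{w\}\cup B_w$, put
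\[
(\rho\mathbf P)_u=(1-\theta_u)P^v_u+\theta_uP^w_u,\qquad\theta_u=\min(1,h^w_u).
\]
The definitions agree at the nodes of $S$, and $\rho\iota=1$. The anchor coordinates of $D\rho\mathbf P$ are convex combinations of coordinates of $\widetilde D\mathbf P$. For $u\in B_w$,
\[
\partial(\rho\mathbf P)_u=(1-\theta_{u'})\,\partial P^v_u+\theta_{u'}\,\partial P^w_u+(\partial\theta_u)(P^w_u-P^v_u).
\]
Only the last term needs attention. We have $\sigma_u|\partial\theta_u|^p\le m_u$, and
\[
P^w_u-P^v_u=\sum_{x\in(w,u]}(\partial P^w_x-\partial P^v_x)+(P^w_w-P^v_v)-\sum_{x\in(v,w]}\partial P^v_x .
\]
After multiplication by $m_u^{1/p}$, each of these three terms is obtained from the coordinates of $\widetilde D\mathbf P$ by a linear map of norm $\lesssim1$. For the first, use (\ref{poincare}) on $B_w$. For the second, use (\ref{mass}) on $B_w$. For the third, use (\ref{mass}) on $B_w$ and then (\ref{poincare}) on $B_v$. Thus $D\rho\prec\widetilde D$, and $\lambda(D)\lesssim\lambda(\widetilde D)\lesssim1$.
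\end{proof}

\section{The Interpolation Operator}\label{interp}
We return to the setting of Section~\ref{spaces}. In Sections~\ref{lifting} and \ref{besovtosob}, $\Xi\subset\R^d$ is a finite set and constants depend only on $d$, $s$ and $p$.

\subsection{Lifting to a tree}\label{lifting}
For $P\in\Pi_n$ and a cube $Q$, let $|P|_Q^2$ be the mean value of $P^2$ over $Q$.

\begin{lemma}\label{polydom}
Assign a cube $Q(u)$ to each node of a tree, with $Q(u)\subset Q(u')$. Then the norms $|\cdot|_{Q(u)}$ on $\Pi_n$ are $K$-dominated, with $K=K(n,d)$.
\end{lemma}
\begin{proof}
Let $b_i=x^{\alpha_i}$ be the monomials, listed by nondecreasing degree. Given cubes $R\subset Q$, pick $x_0\in R$. Up to constants depending on $n$ and $d$, the norm of either cube is the one in which the polynomials $(x-x_0)^{\alpha_i}$ are orthogonal with lengths $\ell^{|\alpha_i|}$, where $\ell$ is the side of that cube. The wedge product of the first $r$ of these polynomials is $\beta_r$, as the change of basis is unitriangular. Its length is $\ell^{|\alpha_1|+\dots+|\alpha_r|}$, and no other wedge product of $r$ of them has a smaller exponent. So in these equivalent norms $|\eta|/|\beta_r|$ is a nondecreasing function of $\ell$.
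\end{proof}

\begin{proposition}\label{besov}
There is an interpolation operator $\mathcal J$ for $\Xi$ on $F_p=B^s_{p,p}(\R^d)$ with $\|\mathcal J\|\lesssim1$.
\end{proposition}
\begin{proof}
For $Q\in\QQ_j$, let $\varphi_Q\ge0$ be the tensor product cardinal B-spline of order $n+3$ with support $Q$. It is of class $C^{n+1}$, and $\sum_{Q\in\QQ_j}\varphi_Q=1$. The refinement equation reads
\[
\varphi_Q=\sum_{R\in\QQ_{j+1}}a_{QR}\,\varphi_R,\qquad a_{QR}\ge0,\qquad\sum_{Q\in\QQ_j}a_{QR}=1,
\]
and $a_{QR}>0$ only if $R\subset Q$. Choose $J\ge1$ so that each cube of $\QQ_J$ contains at most one point of $\Xi$.

Consider the chains $u=(Q_0,\dots,Q_j)$ with $0\le j\le J$, $Q_i\in\QQ_i$ and
\[
\pi_u:=a_{Q_0Q_1}\cdots a_{Q_{j-1}Q_j}>0 .
\]
The parent of a chain is obtained by deleting its last cube $Q(u)=Q_j$. This gives one finite tree for each $Q_0$, and its leaves are the chains with $j=J$. The refinement equation implies
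\begin{equation}\label{chains}
\sum_{u:\,Q(u)=Q}\pi_u=1,\qquad\pi_u\varphi_{Q(u)}=\sum_{w'=u}\pi_w\varphi_{Q(w)}\quad\text{if $u$ is not a leaf}.
\end{equation}

Take $V=\Pi_n$, $|\cdot|_u=|\cdot|_{Q(u)}$ and $\sigma_u=\pi_u2^{j(sp-d)}$. At each root, the anchor is the identity map into $(V,|\cdot|_u)$. At a leaf whose cube contains $\xi\in\Xi$, the anchor is $P\mapsto tP(\xi)$, where $t$ is a large parameter. There are no other anchors. Let $D$ be the $\ell_p$ sum of these systems. It is injective, and by Lemma~\ref{polydom} and Theorem~\ref{treethm} there is a projection $\Pi$ onto its range with $\|\Pi\|\lesssim1$, uniformly in $t$.

We write $\partial P_u=P_u$ at the roots, and $\mathcal E(P)=\sum_u\sigma_u|\partial P_u|_u^p$.

{\bf Estimate 1} We first pass from the tree to $\R^d$. Define
\[
\rho P=\sum_{u\text{ leaf}}\pi_u\varphi_{Q(u)}P_u .
\]
By (\ref{chains}), $\rho P=\sum_Q\varphi_Qg_Q$, where $g_Q=\sum_{Q(u)=Q}\pi_u\,\partial P_u$ is a convex combination of increments. Hence (\ref{atoms}) and Jensen's inequality give
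\begin{equation}\label{synth}
\|\rho P\|_{F_p}^p\lesssim\sum_{j\le J}2^{j(sp-d)}\sum_{Q\in\QQ_j}|g_Q|_Q^p\le\mathcal E(P).
\end{equation}
Moreover, $(\rho P)(\xi)$ is a convex combination of the values $P_u(\xi)$ at the leaves with $\xi\in Q(u)$.

{\bf Estimate 2} We next pass from $\R^d$ to the tree. Given $f\in F_p$, let $P_u$ be a best uniform approximation to $f$ on $Q(u)$. At a leaf whose cube contains $\xi\in\Xi$, add a constant so that $P_u(\xi)=f(\xi)$. This at most doubles the error. Then $|\partial P_u|_u\le3\osc(f,Q(u'))$ away from the roots, and $|P_u|_u\le2\sup_{Q(u)}|f|$ at the roots. By (\ref{chains}) and (\ref{oscsum}), $\mathcal E(P)\lesssim\|f\|_{F_p}^p$.

Now let $y\in\R^\Xi$. Let $z(y)$ be the vector with entry $ty(\xi)$ at each leaf anchor belonging to $\x\in\Xi$, and zeros elsewhere. Define $P^y$ by $DP^y=\Pi z(y)$, so that $P^y$ is linear in $y$. If $f|_\Xi=y$ and $P$ is as in Estimate 2, then
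\[
\|z(y)-DP^y\|=\|(1-\Pi)(z(y)-DP)\|\lesssim\mathcal E(P)^{1/p}\lesssim\|f\|_{F_p}.
\]
By Estimate 1, the linear map $X_ty=\rho P^y$ satisfies
\[
\|X_ty\|_{F_p}\lesssim\|f\|_{F_p},\qquad\max_\Xi|X_ty-y|\lesssim t^{-1}\|f\|_{F_p}.
\]
So $Y_ty=(X_ty)|_\Xi$ tends to the identity of the finite dimensional space $\R^\Xi$ as $t\to\infty$. For large $t$, its inverse has norm at most $2$ with respect to the trace norm $\inf\{\|f\|_{F_p}:f|_\Xi=y\}$. Put $\mathcal Jf=X_tY_t^{-1}(f|_\Xi)$.
\end{proof}

\subsection{From Besov to Sobolev spaces}\label{besovtosob}
The part of a function that distinguishes $F_2$ from $F_p$ either vanishes on $\Xi$ or can be computed from the data.

\begin{lemma}\label{split}
There are linear operators $\mathcal K$ and $\mathcal R$ such that $\mathcal Kf$ depends only on $f|_\Xi$, $f=\mathcal Kf+\mathcal Rf$ on $\Xi$, and, for all $a,a'\in\{2,p\}$,
\[
\|\mathcal Kf\|_{F_a}\lesssim\|f\|_{F_a},\qquad\|\mathcal Rf\|_{F_{a'}}\lesssim\|f\|_{F_a}.
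\]
\end{lemma}
\begin{proof}
By Markov's inequality there is $l=l(n,d)$ with the following property. If a cube $Q$ is divided into $2^{ld}$ equal subcubes and one point is chosen in each, then $\sup_Q|P|$ is at most twice the maximum of $|P|$ on these points, for all $P\in\Pi_n$. Call a half-open dyadic cube of side at most $1$ \emph{filled} if each of these subcubes meets $\Xi$. There are finitely many filled cubes. For each of them, fix one point of $\Xi$ in every subcube, and let $P_Qf\in\Pi_n$ be the least squares fit to $f$ at those points. Then $\sup_Q|f-P_Qf|\lesssim\osc(f,Q)$.

If $x$ lies in a filled cube, let $Q$ be the smallest one, let $h(x)$ be its side, and put $\tilde f(x)=P_Qf(x)$. The function $\tilde f$ depends only on $f|_\Xi$, and $|f-\tilde f|\lesssim h^sf^\sharp$ where it is defined.

Call a wavelet index $I$ \emph{good} if all dyadic cubes of side $\ell_I$ that meet $\supp\psi_I$ are filled. Call it \emph{sparse} if it is not good and $\supp\psi_I$ meets $\Xi$. Define
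\[
\mathcal Kf=\sum_{I\text{ good}}c_I(\tilde f)\psi_I,\qquad\mathcal R_1f=\sum_{I\text{ good}}c_I(f-\tilde f)\psi_I,\qquad\mathcal R_2f=\sum_{I\text{ sparse}}c_I(f)\psi_I,
\]
and $\mathcal R=\mathcal R_1+\mathcal R_2$. The omitted wavelets vanish on $\Xi$, so $f=\mathcal Kf+\mathcal Rf$ there.

If $I$ is good and $\ell_I=2^{-j}$, then $\ell_I^{-s}|c_I(f-\tilde f)|\lesssim\MM g_j$ on $Q_I$, where $g_j=(2^jh)^s\ind_{\{h\le2^{-j}\}}f^\sharp$. Since $\sum_jg_j\lesssim f^\sharp$, the Fefferman--Stein inequality and Lemma~\ref{osclemma} give $\|\mathcal R_1f\|_{F_{a'}}\lesssim\|f\|_{F_a}$. The bound for $\mathcal K$ follows, as $\mathcal Kf+\mathcal R_1f$ is a subseries of the wavelet expansion of $f$.

If $I$ is sparse, a fixed dilate of $Q_I$ contains both a point of $\Xi$ and a cube of side $2^{-l}\ell_I$ free of $\Xi$. Let $E_I$ be the concentric half of that cube. On $E_I$ we have $\dist(\cdot,\Xi)\approx\ell_I$, so the sets $E_I$ have bounded overlap. Also $\ind_{Q_I}\lesssim\MM\ind_{E_I}$ and $\ind_{E_I}\lesssim\MM\ind_{Q_I}$. By the Fefferman--Stein inequality we may therefore replace $Q_I$ by $E_I$ in (\ref{wavelet}), after which the index $a$ no longer matters. Thus $\|\mathcal R_2f\|_{F_{a'}}\approx\|\mathcal R_2f\|_{F_a}\lesssim\|f\|_{F_a}$.
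\end{proof}

\subsection{The mesh ratio is not needed}
We now come to the main results.

\begin{theorem}[Stable Interpolation]\label{main}
Let $\M$ be $\R^d$ or a compact Riemannian manifold of dimension $d$, let $1<p<\infty$, and let $s>d/p$. Every closed set $E\subset\M$ has an interpolation operator $\I$ on $H^s_p(\M)$ such that
\[
\|\I f\|_{H^s_p}\le C\inf\{\|g\|_{H^s_p}:g=f\text{ on }E\},
\]
where $C$ depends only on $\M$, $s$ and $p$.
\end{theorem}
\begin{proof}
Since $\I f$ depends only on $f|_E$, it is enough to bound $\|\I\|$.

Let $\M=\R^d$ and let $E=\Xi$ be finite. For $f\in F_2$ put $v=\mathcal J\mathcal Rf$. Then $\|v\|_{F_p}\lesssim\|f\|_{F_2}$. On $\Xi$ we have $v=\mathcal Rf=f-\mathcal Kf$, so $v$ depends only on $f|_\Xi$ and $\mathcal Kv=\mathcal K(f-\mathcal Kf)$. Define
\[
\I f=\mathcal Kf+\mathcal K(f-\mathcal Kf)+\mathcal Rv .
\]
By Lemma~\ref{split}, $\|\I f\|_{F_2}\lesssim\|f\|_{F_2}$. On $\Xi$ we have $\I f=\mathcal Kf+v=f$.

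Let $\M$ be compact and $E$ finite. Fix a finite smooth partition of unity $(\eta_i)$, and smooth functions $\tilde\eta_i$ that are supported in charts and equal $1$ on $\supp\eta_i$. In the $i$th chart, let $\I_i$ be the Euclidean operator for $E\cap\supp\tilde\eta_i$. Then $\I f=\sum_i\tilde\eta_i\,\I_i(\eta_if)$ has the required properties.

For general $E$, choose finite sets $\Xi_1\subset\Xi_2\subset\cdots$ whose union is dense in $E$. As $H^s_p$ is separable and reflexive, a subsequence of their interpolation operators converges in the weak operator topology. Point evaluations are continuous, so the limit is an interpolation operator for $E$.
\end{proof}

Whitney's problem is usually posed for the space $L^{m,p}(\R^d)$ of functions with $\nabla^mf\in L_p$. That version follows by dilation.

\begin{corollary}\label{homog}
Let $1<p<\infty$ and let $m>d/p$ be an integer. Every closed set $E\subset\R^d$ has an interpolation operator $\I$ on $L^{m,p}(\R^d)$ with $\|\nabla^m\I f\|_p\le C(m,d,p)\|\nabla^mf\|_p$.
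\end{corollary}
\begin{proof}
Let $\Xi\subset E$ be finite. For $y\in\R^\Xi$ and $\varepsilon\ge0$, put
\[
\|y\|_\varepsilon=\inf\{\|\nabla^mg\|_p+\varepsilon\|g\|_p:\ g\in W^m_p,\ g|_\Xi=y\}.
\]
Then $\|y\|_\varepsilon\to\|y\|_0$ as $\varepsilon\to0$. For $\varepsilon>0$, Theorem~\ref{main} applied to a dilate of $\Xi$ gives a linear map $X_\varepsilon$ with $(X_\varepsilon y)|_\Xi=y$ and $\|\nabla^mX_\varepsilon y\|_p\lesssim\|y\|_\varepsilon$. Projecting onto the image of $\Pi_{m-1}$ in the normed space defined by the seminorm $\|\cdot\|_0$, we get a linear map $\pi:\R^\Xi\to\Pi_{m-1}$ with
\[
\|y-\pi y\|_0\lesssim\inf_{P\in\Pi_{m-1}}\|y-P\|_0 .
\]
If $y=f|_\Xi$, this infimum is at most $\|\nabla^mf\|_p$. Indeed, there are $g_i\in C_c^\infty$ with $\|\nabla^m(f-g_i)\|_p\to0$ \cite{HK}, and then $f-g_i-P_i\to0$ on $\Xi$ for suitable $P_i\in\Pi_{m-1}$. So the interpolants $\pi y+X_\varepsilon(y-\pi y)$ satisfy the required bound in the limit $\varepsilon\to0$.

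Choose $\Xi_j$ as in the previous proof, with $\Xi_1$ so large that every element of $\Pi_{m-1}$ vanishing on $\Xi_1$ vanishes on $E$. Modulo these polynomials, $L^{m,p}$ is a reflexive Banach space under $\|\nabla^mf\|_p+\max_{\Xi_1}|f|$, and evaluation at any point of $E$ is continuous. Take weak limits in this quotient along ultrafilters, first as $\varepsilon\to0$ and then as $j\to\infty$, and lift the result linearly to $L^{m,p}$.
\end{proof}

\begin{theorem}[Kernel Spaces]\label{kernel}
Let $\kappa$ be a Sobolev kernel on $\M$, for instance $\kappa_{m,\M}$ with $m>d/2$, and let $1<q<\infty$. For every finite $\Xi\subset\M$ there is a projector $\PP_\Xi$ of $L_q(\M)$ onto $S_\Xi$ whose norm is bounded by a constant $C$ depending only on $\kappa$, $\M$ and $q$. In particular,
\[
\|f-\PP_\Xi f\|_q\le(1+C)\dist_{L_q}(f,S_\Xi).
\]
\end{theorem}
\begin{proof}
Let $\LL$ be as in Definition~\ref{kerdef}, and let $\I$ be the operator of Theorem~\ref{main} for $\Xi$. Then $\LL\I\LL^{-1}$ is a uniformly bounded projector on $L_p$. Its null space consists of those $g$ for which $\LL^{-1}g$ vanishes on $\Xi$, that is, $\int g\,\kappa(\cdot,\xi)=0$ for all $\xi\in\Xi$. So its adjoint $\PP_\Xi$ is a projector on $L_q$ with range $S_\Xi$. The last statement is Lebesgue's lemma.
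\end{proof}

\section{Example: Four Centers in the Plane}\label{example}
Let $\kappa$ be the Mat\'ern kernel on $\R^2$ with $\hat\kappa(\omega)=(1+|\omega|^2)^{-2}$. It has the same singularity, $|x|^2\log|x|$, as the thin plate spline and the kernel $\kappa_{2,\mathbb S^2}$ of \cite{HNW}. For $q<2$, Theorem~\ref{kernel} for this kernel can be deduced from \cite{FIL}, while $q>2$ lies outside the range of that paper. We show that no single choice of projectors serves both ranges.

\begin{proposition}
Let $p<2<q$ be conjugate, and let $\Xi=\{(j\delta,0):j=0,1,2,3\}$ with $\delta$ small. If a projector onto $S_\Xi$ has norm at most $A$ on both $L_p$ and $L_q$, then
\[
A\gtrsim\delta^{1/q-1/2}\,(\log1/\delta)^{-1/2},
\]
with a constant depending only on $q$.
\end{proposition}
\begin{proof}
The space $S_\Xi$ has the basis of divided differences $g_0,\dots,g_3$ given by
\[
\hat g_k(\omega)=\delta^{-k}(1-e^{-i\delta\omega_1})^k\hat\kappa(\omega).
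\]
Each $g_k$ is an average of translates of $\partial_1^k\kappa$ by at most $3\delta$. Hence, as $\delta\to0$, we have $g_k\to\partial_1^k\kappa$ in $L_p$ for $k\le3$, and in $L_q$ for $k\le2$. These limits are linearly independent.

By Plancherel's theorem, $\|g_3\|_2^2\lesssim\log1/\delta$. Let $\psi\ne0$ be a Schwartz function with $\hat\psi\ge0$ supported in the disc of radius $1/2$ about $(1,0)$, and put $\psi_\delta=\delta^{-2}\psi(\cdot/\delta)$. Fourier inversion gives $|\psi_\delta*g_3(3\delta/2,0)|\approx\delta^{-1}$. Since $\|\psi_\delta\|_p\approx\delta^{-2/q}$, it follows that $\|g_3\|_q\gtrsim\delta^{2/q-1}$.

Let $g=\sum_kc_kg_k$. The convergence in $L_p$ gives $|c_3|\lesssim\|g\|_p$. Pairing $g$ with fixed test functions dual to the $\partial_1^k\kappa$ gives $\max_k|c_k|\lesssim\|g\|_q$. Therefore $|c_3|\|g_3\|_q\lesssim\|g\|_q$.

Now let $\phi(f)$ be the coefficient of $g_3$ in the projection of $f$. This functional has norm $\lesssim A$ on $L_p$ and $\lesssim A\delta^{1-2/q}$ on $L_q$. By interpolation, its norm on $L_2$ is $\lesssim A\delta^{1/2-1/q}$. Since $\phi(g_3)=1$, the result follows.
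\end{proof}

The least squares projector is self-adjoint, so it has the same norm on $L_p$ as on $L_q$. For these four centers, its norm on $L_q$ therefore tends to infinity for every $q\in(1,\infty)$ other than $2$. Shadrin's theorem thus has no direct analogue for this kernel, although by Theorem~\ref{kernel} uniformly bounded projectors exist for each such $q$ separately.

\end{document}
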